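\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint,geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bM}{\mathbf{M}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Rayleigh scattering and radiative transfer for the wave equation in random media of arbitrary contrast}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper concerns long waves in a random medium with correlation length $\eps$, in dimension $d\ge2$. The contrast of the medium is fixed and need not be small. Corrector expansions justify a deterministic description of such waves up to times of order $\eps^{-d/2}$. We prove that such a description holds for all times $o(\eps^{-d})$, and that this is optimal. On the time scale $\eps^{-d}$ we identify what replaces it: the mean wave is damped according to Rayleigh's law, and the averaged Wigner function converges to the solution of a radiative transfer equation. The proof uses the Localized Orthogonal Decomposition (LOD) with respect to an $L^2$-projection, which turns the strongly heterogeneous equation into a weakly random lattice equation.
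\end{abstract}

\section{Introduction}

We study the long-time behavior of the solution $u^\eps$ of the wave equation
\begin{equation}\label{wave}
\begin{aligned}
\partial_{tt}u^\eps-\nabla\cdot\big(a(x/\eps)\nabla u^\eps\big)&=0&&\text{in }\R^d\times(0,\infty),\\
u^\eps(\cdot,0)=f,\qquad \partial_tu^\eps(\cdot,0)&=g&&\text{in }\R^d.
\end{aligned}
\end{equation}
The coefficient $a$ is a stationary random field with a finite range of dependence, and $\eps$ is the ratio of its correlation length to the wavelength. The fluctuations of $a$ are of order one. This is the situation of ultrasound in a composite, or of long seismic waves in rock.

On bounded time intervals, $u^\eps$ converges to the solution of a homogenized equation. The physical literature predicts how this description ends \cite{She06}. Each heterogeneity scatters a small part of the wave, at a rate proportional to the $(d+1)$-st power of the frequency. This is Rayleigh's law. After a time of order $\eps^{-d}$ a finite fraction of the wave has been scattered, and its intensity should solve a radiative transfer equation.

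The available proofs fall short of this prediction in one of two ways. Long-time homogenization allows any contrast, but stops at times of order $\eps^{-d/2}$ \cite{BeG19,DGR24}. Derivations of transport equations for waves reach the scattering time, but let the fluctuations of the medium tend to zero \cite{But15,LuS07}. Section \ref{survey} discusses both lines of work.

We prove the prediction for every fixed contrast and every $d\ge2$. Our starting point is the idea of Abdulle and Henning \cite{AbH17} to homogenize the wave equation by deriving an equation for the $L^2$-projection of the solution onto a coarse space, with correctors in the kernel of that projection. They used it to construct a numerical method. We use it as an exact change of variables. The coarse equation retains all the randomness that causes scattering, and this randomness is small even though that of $a$ is not.

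Section \ref{motivation} contains the setting and explains the approach. The decomposition is introduced in Section \ref{lod}. The results are stated and compared with earlier work in Section \ref{results}, and proved in Section \ref{proofs}. In Section \ref{model} we show that the scattering rate is positive for the random checkerboard.

\section{Motivation - Weak coupling by $L^2$-projection}\label{motivation}

We work under the following assumptions.
\begin{itemize}
\item[(H0) $\bullet$] $d\ge2$, and $(Y_n)_{n\in\Z^d}$ are independent, identically distributed random variables with values in a Polish space;
\item $a(n+x)=\mathcal A(x,(Y_{n+n'})_{|n'|\le r})$ for $n\in\Z^d$ and $x\in[0,1)^d$, where $r\in\mathbb N_0$ and $\mathcal A$ is a measurable map into the real symmetric matrices with spectrum in $[\alpha,\beta]\subset(0,\infty)$;
\item $f\in L^2(\R^d)$ and $g\in\dot H^{-1}(\R^d)$ are real, deterministic and independent of $\eps$.
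\end{itemize}
Random checkerboards and Poisson inclusions of bounded size are examples. Let $\Psi$ be the corrector matrix. This is the $\Z^d$-stationary field such that $\Psi\xi$ is a gradient and $\nabla\cdot(a\Psi\xi)=0$ for all $\xi\in\R^d$, and $\E\int_{[0,1)^d}\Psi=I$. We set
\[
a^\eps=a(\cdot/\eps),\quad a^0=\E\int_{[0,1)^d}a\Psi,\quad \LL_\eps=-\nabla\cdot a^\eps\nabla\ \ (\eps\ge0),\quad\omega_0(\xi)=(a^0\xi\cdot\xi)^{1/2}.
\]
Two known facts are used.
\begin{itemize}
\item[(F1)] \emph{Qualitative homogenization} \cite{JKO94}. Almost surely the following holds. If $v_\eps\rightharpoonup v$ in $H^1_{\rm loc}$ and $\LL_\eps v_\eps$ is bounded in $L^2_{\rm loc}$, then $a^\eps\nabla v_\eps\rightharpoonup a^0\nabla v$ in $L^2_{\rm loc}$. If also $v\in C^1$, then $\nabla v_\eps-\Psi(\cdot/\eps)\nabla v\to0$ in $L^2_{\rm loc}$. Moreover $\chi(\LL_\eps)\to\chi(\LL_0)$ strongly on $L^2(\R^d)$ for every bounded continuous $\chi$.
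\item[(F2)] \emph{Large-scale Lipschitz estimate} (\cite{ArS16}, \cite[Theorem 3.3]{AKM19}). There is a random variable $\mathcal X\ge1$ with finite moments of all orders such that
$\fint_{B_{R'}}|\nabla v|^2\le C\fint_{B_R}|\nabla v|^2$
whenever $\mathcal X\le R'\le R$ and $\nabla\cdot(a\nabla v)=0$ in $B_R$.
\end{itemize}

We describe the wave by its complex amplitude
\[
\psi^\eps(t):=u^\eps(t)+\ii\LL_\eps^{-1/2}\partial_tu^\eps(t)=e^{-\ii t\sqrt{\LL_\eps}}\psi^\eps(0),\qquad\psi_0:=f+\ii\LL_0^{-1/2}g .
\]
Then $\E\|\psi^\eps(0)-\psi_0\|^2\to0$, where norms without subscript are $L^2$-, $\ell^2$- or operator norms. Indeed, by uniform boundedness we may assume $\hat g\in C_c^\infty(\R^d\setminus\{0\})$. Take a continuous $0\le\chi\le1$ that vanishes near $0$ and satisfies $\chi(\LL_0)g=g$. By (F1), $\chi(\LL_\eps)\LL_\eps^{-1/2}g\to\LL_0^{-1/2}g$ and $\|\LL_\eps^{-1/2}g\|^2=\langle\LL_\eps^{-1}g,g\rangle\to\|\LL_0^{-1/2}g\|^2$, which gives the claim. In the proofs we therefore take $\psi^\eps(0)=\psi_0$.

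Here is the heuristic behind the proof. Let $P$ take averages over the cells of a mesh whose size is comparable to the wavelength. Functions in the kernel of $P$ oscillate too fast to resonate with the wave, so they can be eliminated by solving coercive corrector problems. The result is a matrix $S(z)$ with
\[
P(\LL_\eps-z)^{-1}P^*=S(z)^{-1}.
\]
An entry of $S$ depends essentially on $\eps^{-d}$ of the variables $Y_n$, each with an influence of order $\eps^d$. Hence $S$ is a translation invariant matrix plus a short-range random perturbation of size $\eps^{d/2}$. Estimating the effect of this perturbation by its norm leads to the time $\eps^{-d/2}$. Since the perturbation is centered, it should only be felt at second order, that is, at the time $\eps^{-d}$.

\section{The LOD for the random medium}\label{lod}

\subsection{Coarse space and correctors}

We choose units in which the mesh consists of the cubes $K_j=j+[0,1)^d$, $j\in\Z^d$. Let $(Pv)_j=\int_{K_j}v$. Then $P^*$ identifies $\ell^2(\Z^d)$ with the piecewise constant functions, and $P^*P$ is the $L^2$-projection onto them. Put
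\[
W=H^1(\R^d)\cap\ker P,\qquad b_z(v,w)=\int a^\eps\nabla v\cdot\nabla w-zvw\qquad(z\in\mathbb C,\ |z|\le\alpha).
\]
Since $\|w\|_{L^2(K_j)}\le\pi^{-1}\|\nabla w\|_{L^2(K_j)}$ if $(Pw)_j=0$, the form $b_z(v,\bar w)$ is coercive on $W$. Fix $\mathfrak b\in C_c^\infty((0,1)^d)$ with integral one and let $\mathcal IU=\sum_jU_j\mathfrak b(\cdot-j)$, so that $P\mathcal IU=U$.

\begin{definition}[Correctors and coarse matrix]
For $U\in\ell^2$ let $Q(U)\in W$ solve $b_z(\mathcal IU+Q(U),w)=0$ for all $w\in W$. We set
\[
\Phi U=\mathcal IU+Q(U),\qquad\phi_j=\Phi\delta_j,\qquad S_{ij}=b_z(\phi_j,\phi_i).
\]
The same objects for the coefficient $a^0$ are denoted by $\phi_j^0$ and $S^0$.
\end{definition}

The matrix $S$ is symmetric, holomorphic in $z$, and real for real $z$. The next lemma is deterministic. The decay estimate is that of M{\aa}lqvist and Peterseim \cite{MaP14}. See \cite{HaP23,Owh17} for piecewise constants and \cite{Pet17} for frequency dependent correctors.

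\begin{lemma}[Properties of the coarse matrix]\label{det}
With $C,c>0$ depending only on $d,\alpha,\beta$,
\begin{equation}\label{decay}
\|\phi_j\|_{H^1(K_i)}+|S_{ij}|\le Ce^{-c|i-j|},\qquad(\LL_\eps-z)\Phi U=P^*SU .
\end{equation}
If $\Im z>0$, then
\begin{equation}\label{diss}
\Im\langle SU,U\rangle\le-\Im z\,\|U\|^2,\qquad G:=S^{-1}=P(\LL_\eps-z)^{-1}P^* .
\end{equation}
If $\phi'_j$ and $S'$ belong to a second coefficient $a'$ with the same bounds, then
\begin{equation}\label{sens}
S_{ij}-S'_{ij}=\int(a^\eps-a')\nabla\phi_j\cdot\nabla\phi_i' .
\end{equation}
\end{lemma}

\begin{proof}
Coercivity gives $\|\phi_j\|_{H^1}\le C$. Let $\rho=\exp(c\min\{|x-j|,R\})$ and test the equation for $\phi_j$ with $\rho^2\bar\phi_j-\mathcal IP(\rho^2\bar\phi_j)\in W$. For $i\ne j$ the function $\phi_j$ has mean zero on $K_i$, so $|P(\rho^2\phi_j)_i|\le Cc\|\rho^2\nabla\phi_j\|_{L^2(K_i)}$. We obtain $(\alpha-\alpha\pi^{-2}-Cc)\|\rho\nabla\phi_j\|^2\le C$. Choosing $c$ small and letting $R\to\infty$ proves the decay.

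Since $v-\Phi Pv\in W$, we have $b_z(\Phi U,v)=\sum_i(SU)_i(Pv)_i$ for all $v\in H^1$. This is the equation in \eqref{decay}. The choice $v=\overline{\Phi U}$ and the bound $\|\Phi U\|\ge\|U\|$ give the inequality in \eqref{diss}. Applying $P(\LL_\eps-z)^{-1}$ to the equation gives the formula for $S^{-1}$. Finally $b_z(\phi_j,\phi'_i)=S_{ij}$ and $b'_z(\phi_i',\phi_j)=S'_{ij}$, which yields \eqref{sens}.
\end{proof}

\begin{definition}[Localized matrix]\label{loc}
For $|i-j|\le k$ let $S^k_{ij}$ be the entry $S_{ij}$ computed with the coefficient that equals $a^\eps$ on the patch $B(i,k)\cup B(j,k)$ and $\alpha I$ elsewhere. For $|i-j|>k$ let $S_{ij}^k=0$.
\end{definition}

By \eqref{decay} and \eqref{sens}, $\|S-S^k\|\le Ce^{-ck}$ for a smaller $c>0$.

\subsection{The averaged matrix}\label{avg}

Whenever the mesh is used, we assume that $\eps$ is \emph{dyadic}, meaning that $\eps=2^{-l}$ with $l\in\mathbb N$. The general case will follow by scaling. We write $e_\xi=(e^{\ii\xi\cdot j})_j$ for plane waves and $\fint d\xi$ for the mean over $[-\pi,\pi]^d$. The Fourier transform is $\hat v(\xi)=\int e^{-\ii\xi\cdot x}v\,dx$, and $D=-\ii\nabla$.

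By stationarity, $(\E S)e_\xi=s_\eps(\xi,z)e_\xi$. The symbol $s_\eps$ is even in $\xi$, real for real arguments, and holomorphic and uniformly bounded for $|\Im\xi|<c/2$, $|z|<\alpha$. By (F1) and \eqref{decay}, every weak limit of $\phi_j$ solves the problem that defines $\phi_j^0$. Hence almost surely $\phi_j\rightharpoonup\phi^0_j$ and $S_{ij}\to S^0_{ij}$, also along convergent sequences of $z$. Therefore $s_\eps\to s_0$ locally uniformly with all derivatives. By \eqref{diss},
\[
\frac1{s_0(\xi,z)}=\sum_{l\in2\pi\Z^d}\frac{Z(\xi+l)}{\omega_0(\xi+l)^2-z},\qquad Z(\xi):=\varpi(\xi)\varpi(-\xi),\quad\varpi(\xi):=\int_{K_0}e^{\ii\xi\cdot x}dx .
\]
Near $(\xi,z)=(0,0)$ this gives $s_0=(\omega_0^2-z)/Z_0$, where $Z_0$ is holomorphic, $Z_0(0,0)=1$ and $Z_0(\xi,\omega_0(\xi)^2)=Z(\xi)$. By Rouch\'e's theorem there are $r_0>0$ and $z_0\in(0,\alpha)$ such that, for small $\eps$ and complex $|\xi|\le4r_0$, $|z|\le z_0$,
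\begin{equation}\label{factor}
s_\eps(\xi,z)=\frac{\Lambda_\eps(\xi)-z}{Z_\eps(\xi,z)},\qquad|\Lambda_\eps|\le\frac{z_0}4,\qquad\Lambda_\eps\to\omega_0^2,\qquad Z_\eps\to Z_0\ne0 .
\end{equation}
These functions are holomorphic and converge uniformly. The root $\Lambda_\eps$ is even, and real for real $\xi$. Put $E_0=\alpha r_0^2$. For $0<E<E_0$, the zero set of $s_0(\cdot,E)$ in $[-\pi,\pi]^d$ is the ellipsoid $\Gamma_E=\{\omega_0^2=E\}$, and $\nabla s_0=\nabla\omega_0^2/Z\ne0$ on it.

\section{Main results and survey of other approaches}\label{results}

\subsection{The mean wave and the lifetime of homogenization}

Order $\Z^d$ lexicographically and let $\mathcal F_n=\sigma(Y_{n'}:n'\le n)$. A superscript $(n)$ indicates that $Y_n$ has been replaced by an independent copy.

\begin{definition}[Scattering kernel]
Let $T_n$ be the symmetric part of the matrix $\int(\Psi^{(n)})^{T}(a-a^{(n)})\Psi\,dx$, and let $\Theta=\E[T_0\,|\,\mathcal F_0]$. For $\xi\neq0$ we define
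\[
\Sigma(\xi,d\xi')=\frac{\pi}{\omega_0(\xi)}\,\E\big[(\xi'\cdot\Theta\xi)^2\big]\,\delta\big(\omega_0(\xi')^2-\omega_0(\xi)^2\big)\frac{d\xi'}{(2\pi)^d},\qquad\gamma(\xi)=\tfrac12\Sigma(\xi,\R^d).
\]
\end{definition}

We will see that $\Theta$ has moments of all orders. The rate $\gamma$ is homogeneous of degree $d+1$.

\begin{theorem}[Rayleigh's law]\label{rayleigh}
Assume {\rm(H0)}. There are a real even function $\Omega$ and a real even polynomial $\mathfrak p$ of degree at most $d+1$, both independent of $f$ and $g$, such that for every $T>0$
\begin{equation}\label{mean}
\lim_{\eps\to0}\ \sup_{0\le t\le T\eps^{-d}}\Big\|\E\psi^\eps(t)-e^{-\ii t\,\Omega(\eps D)/\eps}\,e^{-\eps^dt\,\gamma(D)}\psi_0\Big\|=0 .
\end{equation}
As $\xi\to0$, we have $\mathfrak p(\xi)=a^0\xi\cdot\xi+O(|\xi|^4)$ and $\Omega(\xi)=\mathfrak p(\xi)^{1/2}+O(|\xi|^{d+1-\delta})$ for every $\delta>0$.
\end{theorem}

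\begin{theorem}[Lifetime of homogenization]\label{life}
Assume {\rm(H0)}. If $\eps^dT_\eps\to0$, then
\begin{equation}\label{hom}
\lim_{\eps\to0}\ \sup_{0\le t\le T_\eps}\E\big\|u^\eps(t)-\Re\big(e^{-\ii t\,\Omega(\eps D)/\eps}\psi_0\big)\big\|^2=0 .
\end{equation}
If $T_\eps=\eps^{-d+\delta}$ with $\delta>0$, then $\Omega$ can be replaced by $|\mathfrak p|^{1/2}$. On the other hand, for every $\tau>0$,
\begin{equation}\label{fail}
\lim_{\eps\to0}\ \inf_{v\in L^2(\R^d)}\E\big\|u^\eps(\tau\eps^{-d})-v\big\|^2=\frac12\int\big(1-e^{-2\tau\gamma(\xi)}\big)|\hat\psi_0(\xi)|^2\frac{d\xi}{(2\pi)^d}.
\end{equation}
\end{theorem}

For $d=2$ we have $\mathfrak p=\omega_0^2$, so the classical homogenized equation is valid up to the time $\eps^{-2+\delta}$. For $d=3$ one fourth order correction suffices up to the time $\eps^{-3+\delta}$. If $\gamma>0$, as for the checkerboard of Section \ref{model}, then \eqref{fail} excludes every deterministic approximation on the time scale $\eps^{-d}$.

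\subsection{The scattered wave}

Let $\xi_\tau$ be the Markov jump process with jump rates $\Sigma$, and let $x_\tau=\int_0^\tau\nabla\omega_0(\xi_{\tau'})d\tau'$. Let $\mathcal W_\tau$ be the distribution of $(x_\tau,\xi_\tau)$ when $\xi_0$ is distributed according to the finite measure $(2\pi)^{-d}|\hat\psi_0|^2d\xi$. It solves the radiative transfer equation
\[
\partial_\tau\mathcal W+\nabla\omega_0(\xi)\cdot\nabla_x\mathcal W=\int\Sigma(\xi,d\xi')\big(\mathcal W(x,\xi')-\mathcal W(x,\xi)\big).
\]

\begin{theorem}[Radiative transfer]\label{rte}
Assume {\rm(H0)}. For all $q,y\in\R^d$ the functions
\[
J^\eps(\tau)=\E\int e^{\ii\eps^dq\cdot x}\,\psi^\eps(x+y,\tau\eps^{-d})\,\overline{\psi^\eps(x,\tau\eps^{-d})}\,dx
\]
converge weak-$\ast$ in $L^\infty(0,\infty)$ to $\int e^{\ii q\cdot x+\ii y\cdot\xi}\,d\mathcal W_\tau(x,\xi)$ as $\eps\to0$.
\end{theorem}

Up to a phase factor that tends to one, $J^\eps$ is the Fourier transform of the averaged Wigner function of $\psi^\eps$ on the scale $\eps^{-d}$. This function therefore converges to $\mathcal W$ as a distribution in $(\tau,x,\xi)$. We do not prove convergence of $J^\eps$ at fixed $\tau$, and none of the three theorems gives a rate of convergence.

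\subsection{Survey on other approaches to long waves in random media}\label{survey}

In periodic media, long-time dispersion is described by Bloch waves \cite{DLS14,SaS91}. Benoit and Gloria \cite{BeG19} and Duerinckx, Gloria and Ruf \cite{DGR24} treat random media by expansions in higher order correctors. To our knowledge these are the strongest earlier results for \eqref{wave} at fixed contrast. They give error rates and also cover long-range correlations. Since only about $d/2$ stationary correctors exist, their time range does not exceed the order $\eps^{-d/2}$. Theorem \ref{life} doubles this exponent and shows that it cannot be increased further. For the elliptic equation, it was known that averages can be expanded beyond order $d/2$, by Bourgain \cite{Bou18} at small contrast and by Duerinckx \cite{Due23} without that restriction.

Transport equations for waves were derived formally in \cite{RPK96}. Proofs were given for the Schr\"odinger equation with a weak potential by Erd\H os and Yau \cite{ErY00}, and with dilute scatterers by Eng and Erd\H os \cite{EnE05}. Weakly random lattices and weakly random continuous media were treated by Lukkarinen and Spohn \cite{LuS07} and by Butz \cite{But15}. In these works the kernel is given by the covariance of the medium or by an isolated scatterer. In our regime the heterogeneities are neither weak nor dilute, and the kernel involves their interactions through $\Psi$. The covariance of $\Theta$ plays the role of the effective fluctuation tensor of \cite{DGO20,MoO16}. We know of no earlier proof of Rayleigh's law or of radiative transfer in this regime.

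Several ingredients of our proof are borrowed. The coarse equation for the $L^2$-projection follows \cite{AbH17}. Fluctuations of order $\eps^{d/2}$ for LOD coefficients were established by Fischer, Gallistl and Peterseim \cite{FGP21}. The scheme of Section \ref{dysonsec} is that of Black, Drogin and Hern\'andez \cite{BDH25} for the weakly disordered Anderson model: a matrix Khintchine inequality, a restriction estimate, concentration of resolvent entries, and self-consistent equations. It has precursors in \cite{Bou02,SSW02}. Dyson equations for matrices with correlated entries appear in \cite{AEK19}. Our contribution is the reduction of a problem without small coupling to this framework, the treatment of the resulting dependent and energy dependent matrices, and the identification of the limit.

\section{Proofs of the main results}\label{proofs}

We write $\kappa=\eps^d$ and $V=S-\E S$. Section \ref{fluct} describes $V$. Sections \ref{dysonsec} and \ref{limits} compute the first two moments of $G$. The theorems are deduced in Section \ref{final}.

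\subsection{Fluctuations of the coarse matrix}\label{fluct}

\begin{lemma}\label{cov}
For $|z|\le\alpha$ and $2\le p<\infty$,
\[
(\E|V_{ij}|^p)^{1/p}\le C_p\kappa^{1/2}e^{-c|i-j|},\qquad|\E V_{ij}V_{lm}|+|\E\bar V_{ij}V_{lm}|\le C\kappa\,e^{-c\operatorname{diam}\{i,j,l,m\}}.
\]
If $z$ tends to a real number $E$ as $\eps\to0$, then $\kappa^{-1}\E V_{ij}V_{lm}$ and $\kappa^{-1}\E\bar V_{ij}V_{lm}$ both converge to
\[
\int_{\R^d}\E\big[(\nabla\phi^0_i\cdot\Theta\nabla\phi^0_j)(\nabla\phi^0_l\cdot\Theta\nabla\phi^0_m)\big]dx,
\]
where the functions $\phi^0_j$ are taken at $z=E$.
\end{lemma}

\begin{proof}
\emph{Step 1 (gradients).} The variable $Y_n$ influences $a$ only on $Q_n=n+[-r,r+1)^d$. Let $\mathcal X_n$ be the radius of (F2) at the point $n$, enlarged so that $Q_n\subset B(n,\mathcal X_n)$. We claim that
\begin{equation}\label{grad}
\fint_{\eps Q_n}|\nabla\phi_j|^2\le C\mathcal X_n^de^{-2c|\eps n-j|},\qquad\int_{Q_n}|\Psi|^2\le C\mathcal X_n^d .
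\end{equation}
The second bound follows from (F2) with $R\to\infty$ and the ergodic theorem. The first follows from \eqref{decay} if $\eps\mathcal X_n>1$, so let $\eps\mathcal X_n\le1$. By \eqref{decay} and local boundedness for the subsolution $|\phi_j|$, we have $|\LL_\eps\phi_j(x)|\le Ce^{-c|x-j|}$. Let $v_l$ be the $a^\eps$-harmonic function in $B(\eps n,2^{-l})$ with the boundary values of $\phi_j$. The root mean square of $\nabla(\phi_j-v_l)$ on this ball is at most $C2^{-l}e^{-c|\eps n-j|}$. Let $L$ be maximal with $2^{-L}\ge\eps\mathcal X_n$. On $B(\eps n,2^{-L})$ write
\[
\phi_j=v_0+\sum_{l<L}(v_{l+1}-v_l)+(\phi_j-v_L).
\]
Applying (F2) to each harmonic term and summing, we bound the root mean square of $\nabla\phi_j$ on this ball by $Ce^{-c|\eps n-j|}$. This implies \eqref{grad}.

\emph{Step 2 (moments).} We have the orthogonal decomposition into martingale differences
\[
V_{ij}=\sum_nd_n^{ij},\qquad d_n^{ij}=\E[S_{ij}-S_{ij}^{(n)}\,|\,\mathcal F_n].
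\]
Such a decomposition is clear for functions of finitely many $Y_n$, and it extends to $L^2$ by density. By \eqref{sens} and \eqref{grad}, the $L^p$-norms of $S_{ij}-S^{(n)}_{ij}$ and of $d_n^{ij}$ are at most $C_p\kappa e^{-c|\eps n-i|-c|\eps n-j|}$. There are $\kappa^{-1}$ points $\eps n$ in each cell. Burkholder's inequality and orthogonality now give the two bounds.

\emph{Step 3 (limit).} Consider
\[
\kappa\sum_n\E\Big|\kappa^{-1}(S_{ij}-S^{(n)}_{ij})-\nabla\phi_i^0(\eps n)\cdot T_n\nabla\phi_j^0(\eps n)\Big|^p .
\]
Since $|\LL_0\phi_j^0|\le Ce^{-c|x-j|}$, the function $\phi_j^0$ is $C^1$ with exponentially decaying gradient. By \eqref{grad}, the sum is bounded for $p=4$. Moreover $\E\|\nabla\phi_j-\Psi(\cdot/\eps)\nabla\phi_j^0\|^2\to0$ by (F1), with uniform integrability and tightness supplied by \eqref{grad}. Insert this in \eqref{sens}, symmetrized in $i$ and $j$. As each resampled medium has the law of the original one, the Cauchy--Schwarz inequality shows that the sum tends to zero for $p=1$. By interpolation it does so for $p=2$. We may therefore replace $d_n^{ij}$ by $\kappa\nabla\phi_i^0(\eps n)\cdot\E[T_n|\mathcal F_n]\nabla\phi_j^0(\eps n)$ in the covariances. The matrix $\E[T_n|\mathcal F_n]$ has the law of $\Theta$, so we obtain a Riemann sum for the stated integral.
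\end{proof}

Comparing two nested meshes gives the polynomial dispersion relation.

\begin{lemma}\label{poly}
There is a real even polynomial $\mathfrak p(\xi)=a^0\xi\cdot\xi+O(|\xi|^4)$ of degree at most $d+1$ such that $|\Lambda_\eps(\xi)-\eps^{-2}\mathfrak p(\eps\xi)|\le C_\delta\eps^{d-\delta}$ for real $|\xi|\le r_0$, small dyadic $\eps$ and $0<\delta<1$.
\end{lemma}

\begin{proof}
Let $z=\Lambda_\eps(\xi)$, let $U\in\ell^2$ be deterministic and put $v=\Phi U$. Let $\tilde P$, $\tilde\Phi$, $\tilde S$ be the objects of Section \ref{lod} for the mesh of size $2$, normalized so that $\tilde P^*$ is an isometry. Then $\tilde U=\tilde Pv=\tilde PP^*U$ is deterministic, and $w=v-\tilde\Phi\tilde U$ lies in the kernel of $\tilde P$. Orthogonality gives
\[
\langle SU,U\rangle-\langle\tilde S\tilde U,\tilde U\rangle=b_z(w,\bar w)=\langle SU,Pw\rangle .
\]
By coercivity, this quantity lies between $0$ and $C\|SU\|^2$. By Lemma \ref{cov}, $\E\|SU\|^2\le\|(\E S)U\|^2+C\kappa\|U\|^2$. Take expectations, and let $\|U\|=1$ with $\hat U$ concentrating at $\xi$. Then $(\E S)U\to0$, while $\tilde U$ concentrates at the frequency $2\xi$ and $\|\tilde U\|\ge c$. By scaling, $\E\tilde S$ has the symbol $\frac14s_{\eps/2}(\cdot,4z)$. Hence $|s_{\eps/2}(2\xi,4z)|\le C\kappa$, and \eqref{factor} yields
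\[
\big|\tfrac14\Lambda_{\eps/2}(2\xi)-\Lambda_\eps(\xi)\big|\le C\eps^d .
\]
All derivatives of this difference are bounded uniformly in $\eps$. By interpolation, its $C^{d+2}$-norm on the real ball is $O(\eps^{d-\delta})$. For $\Lambda^\circ_\eps=\eps^2\Lambda_\eps(\cdot/\eps)$ this means
\[
|\nabla^l(\Lambda^\circ_{\eps/2}-\Lambda^\circ_\eps)|\le C_\delta\,\eps^{d+2-l-\delta}\quad\text{on }B(0,r_0\eps),\qquad l\le d+2 .
\]
For $l\le d+1$ we sum over all smaller dyadic scales. Thus $\nabla^l\Lambda_\eps^\circ(0)$ converges with error $O(\eps^{d+2-l-\delta})$, and the limits define $\mathfrak p$. For $l=d+2$ we sum over the larger scales and get $|\nabla^{d+2}\Lambda^\circ_\eps|\le C_\delta\eps^{-\delta}$ on $B(0,r_0\eps)$. Taylor's formula gives the estimate. The form of $\mathfrak p$ follows since $\Lambda_\eps$ is even and tends to $\omega_0^2$.
\end{proof}

\subsection{Equations for the moments of the resolvent}\label{dysonsec}

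In this and the next subsection we fix $y\in\Z^d$ and a sequence of dyadic $\eps\to0$, together with
\[
z=E_\eps+\ii\kappa\eta_\eps,\qquad E_\eps\to E\in(0,E_0),\qquad\eta_\eps\to\eta>0,\qquad q_\eps\to q\in\R^d .
\]
Constants may depend on these limits. We write $X\prec X'$, or $X=O_\prec(X')$, if $\mathbb P(|X|>\kappa^{-\delta}X')=O(\kappa^\infty)$ for every $\delta>0$, uniformly in all indices. Here $O(\kappa^\infty)$ means smaller than every power of $\kappa$. This relation is preserved by sums and maxima over polynomially many indices. It passes to expectations up to $O(\kappa^\infty)$, because all our quantities are bounded by a fixed power of $\kappa^{-1}$.

Let $(AU)_j=e^{\ii\kappa q_\eps\cdot j}U_{j+y}$, $M=\E G$, $\tilde M=\kappa\,\E[G^*AG]$ and $\xi^+=\xi+\kappa q_\eps$. By stationarity there are functions $m,\tilde m,\sigma,h$ of $\xi$ with
\[
Me_\xi=m\,e_\xi,\quad\tilde Me_\xi=\tilde m\,e_{\xi^+},\quad\E[VMV]e_\xi=\sigma\,e_\xi,\quad\E[V^*\tilde MV]e_\xi=\kappa h\,e_{\xi^+}.
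\]
We also set $s=s_\eps(\cdot,z)$, $\varrho=s_\eps(\cdot,E_\eps)$ and $B=(\varrho^2+\kappa^2)^{-1/4}$. Since $|s-\varrho|\le C\kappa$ and $\Im s\le-\kappa\eta_\eps$, we have $|s|\ge cB^{-2}$. Moreover $\fint B^2d\xi\le C|\ln\kappa|$, and $B(\xi^+)$ is comparable to $B(\xi)$.

\begin{proposition}\label{dyson}
With $\nu=1/(4d)$, we have uniformly in $\xi$
\begin{gather}
|m|+|\tilde m|\prec B^2,\qquad(s-\sigma)m=1+O_\prec(\kappa^\nu),\label{dy1}\\
\tilde m(\xi)=\kappa\,\overline{m(\xi^+)}\,m(\xi)\big(e^{\ii y\cdot\xi}+h(\xi)\big)+O_\prec(\kappa^\nu B^2).\label{dy2}
\end{gather}
\end{proposition}

\begin{proof}
\emph{Step 1 (localization and finite volume).} If $\rho$ is bounded and $c'\kappa$-Lipschitz, conjugation by $e^\rho$ changes $S$ by at most $Cc'\kappa$ in norm. For small $c'$, \eqref{diss} therefore gives
\begin{equation}\label{ct}
|G_{ij}|\le C\kappa^{-1}e^{-c'\kappa|i-j|}.
\end{equation}
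So the series defining $s,m,\tilde m,\sigma,h$ converge absolutely and are $\kappa^{-C_0}$-Lipschitz in $(\xi,\kappa q_\eps)$, for some integer $C_0\ge2$. Put $N=\kappa^{-C_0-3}$. It suffices to treat $\xi,\kappa q_\eps\in\frac{2\pi}N\Z^d$.

Let $k=\lceil|\ln\kappa|^2\rceil$ and repeat the variables $Y_n$ with $\eps n\in[-N/2,N/2)^d$ periodically. For this medium, the matrix $S^k$ of Definition \ref{loc} acts on the torus $(\Z/N\Z)^d$ and is stationary there. It satisfies the inequality in \eqref{diss} with $\frac12\Im z$, as one sees by testing with long truncations of periodic sequences. Hence its inverse satisfies \eqref{ct}. In the rows $|i|\le N/4$ it agrees with $S$ up to $O(\kappa^\infty)$. Applying it to truncated columns of $G$ shows that the two inverses agree up to $O(\kappa^\infty)$ for $|i|,|j|\le N/8$. So passing to the torus changes $s,m,\tilde m,\sigma,h$ by $O(\kappa^\infty)$.

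For the rest of the proof, $S$, $V$ and $G$ denote the torus matrices. Let $V_i$ be the matrix that keeps only row $i$ of $V$. It is supported within distance $k$ of $i$, and depends only on the $Y_n$ with $|\eps n-i|\le3k$. By Lemma \ref{cov}, $\|V_i\|\prec\kappa^{1/2}$. Let $1_i$ be the projection onto the sites within distance $13k$ of $i$.

\emph{Step 2 (the multiplier $B$).} Near $\Gamma_E$, the level sets of $\varrho$ are uniformly smooth with Gaussian curvature bounded below. The Fourier transforms of smooth densities on them are $O((1+|j|)^{-(d-1)/2})$ \cite[Chapter VIII]{Ste93}. Away from $\Gamma_E$ the function $B^2$ is uniformly smooth. By the coarea formula, the Fourier multiplier $B^2$ satisfies
\[
|(B^2)_{ij}|\le C|\ln\kappa|\,(1+|i-j|)^{-1/2}.
\]
This also holds on the torus. Indeed $|\nabla^lB^2|\le C_l\kappa^{-1-l}$, so periodization adds only $O(\kappa^\infty)$. For $p=4d+2$, Young's inequality gives $\|B\|_{2\to p}^2=\|B^2\|_{p'\to p}\prec1$. Interpolating with $\|B\|\le\kappa^{-1/2}$, we find
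\begin{equation}\label{B4}
\|B\delta_j\|\prec1,\qquad\kappa\|B\|_{2\to4}^4\prec\kappa^{2\nu}.
\end{equation}
This is where $d\ge2$ is needed.

\emph{Step 3 (square root cancellation).} For every deterministic multiplier $0\le B'\le B$ we claim
\begin{equation}\label{bvb}
\|B'VB'\|\prec\kappa^{1/2}\|B'\|.
\end{equation}
We use the matrix Khintchine inequality \cite[Theorem 4.1.1]{Tro15} with symmetrization: independent centered $n\times n$ matrices $X_i$ satisfy, for $p\ge2$,
\[
\Big(\E\Big\|\sum X_i\Big\|^p\Big)^{1/p}\le C\sqrt{p+\ln n}\,\Big(\E\Big\|\sum(X_iX_i^*+X_i^*X_i)\Big\|^{p/2}\Big)^{1/p}.
\]
Split the sites into $O(k^d)$ classes in each of which the $V_i$ are independent, and take $X_i=B'V_iB'$. Both $X_iX_i^*$ and $X_i^*X_i$ are bounded above by $\|V_i\|^2\,\|1_iB^21_i\|\,B'1_iB'$. Since $\|1_iB^21_i\|\prec1$ and $\sum_i1_i\le Ck^d$, their sum has norm $O_\prec(\kappa\|B'\|^2)$. This proves \eqref{bvb}.

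\emph{Step 4 (a priori bound).} We show that $\|(BSB)^{-1}\|\prec1$. Let $BSBX=F$ and $\delta>0$. Let $\Pi$ be the Fourier projection onto $\{B^{-2}\le\kappa^{1-\delta}\}$, and put $B'=(1-\Pi)B$. By \eqref{diss},
\[
\|\Pi X\|^2\le\kappa^{1-\delta}\|BX\|^2\le C\kappa^{-\delta}\|F\|\,\|X\|.
\]
The multiplier $B(\E S)B$ is bounded below in modulus, so
\[
c\|(1-\Pi)X\|\le\|F\|+\|B'VB'\|\,\|(1-\Pi)X\|+\|BVB\|\,\|\Pi X\|.
\]
By \eqref{bvb}, $\|B'VB'\|\prec\kappa^{\delta/2}$ and $\|BVB\|\prec1$. Hence $\|X\|\prec\kappa^{-\delta}\|F\|$, simultaneously for all $F$. As $\delta$ is arbitrary, the claim follows.

To treat both moments at once, we introduce the block matrices
\[
\mathbf S=\begin{pmatrix}S^*&-\kappa A\\0&S\end{pmatrix},\qquad\bG=\mathbf S^{-1}=\begin{pmatrix}G^*&\kappa G^*AG\\0&G\end{pmatrix},\qquad\bV=\begin{pmatrix}V^*&0\\0&V\end{pmatrix},
\]
and $\bM=\E\bG$. We view them as matrices on the torus with $2\times2$ entries. Since $\kappa\|BAB\|\le1$, we have $\|B^{-1}\bG B^{-1}\|\prec1$. This gives the first bound in \eqref{dy1}. By \eqref{B4} it also gives $|\bG_{ij}|\prec1$, and shows that all rows and columns of $\bG$ have $\ell^4$-norm $O_\prec(\|B\|_{2\to4})$. We also note that $\|\bG\|\le C\kappa^{-1}$.

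\emph{Step 5 (concentration).} Let a prime denote the result of resampling some of the $Y_n$ with $|\eps n-i|\le9k$. Then $\Delta=\bV-\bV'$ satisfies $\Delta=1_i\Delta1_i$ and $\|\Delta\|\prec\kappa^{1/2}$. From $\bG'-\bG=\bG'\Delta\bG=\bG\Delta\bG'$ and $\|1_i\bG'1_i\|\prec1$ we obtain, for every vector $F$,
\begin{equation}\label{swap}
\|1_i(\bG'-\bG)F\|\prec\kappa^{1/2}\|1_i\bG F\|.
\end{equation}
Likewise, $\bG'-\bG=\bG(\Delta+\Delta\bG'\Delta)\bG$ yields
\[
|\bG'_{jl}-\bG_{jl}|\prec\kappa^{1/2}\|1_i\bG^*\delta_j\|\,\|1_i\bG\delta_l\|.
\]
Apply the Efron--Stein inequality to the independent blocks $\{Y_n:\eps n\in K_i\}$. The Cauchy--Schwarz inequality in $i$ and \eqref{B4} give
\begin{equation}\label{var}
\E|\bG_{jl}-\bM_{jl}|^2\prec\kappa\|B\|^4_{2\to4}\prec\kappa^{2\nu}.
\end{equation}

\emph{Step 6 (closing the equation).} For a deterministic matrix $X$ put $\mathcal C[X]=\E[\bV X\bV]$. Row $i$ of $\mathcal C[X]$ involves only $1_iX1_i$, with coefficients $O(\kappa)$, and is supported within distance $13k$ of $i$. Fix a deterministic unit vector $F$ and put $\rho_i=(\E\|1_i\bG F\|^2)^{1/2}$. Then $\sum_i\rho_i^2\prec\kappa^{-2}$.

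Let a prime now denote resampling of all $Y_n$ with $|\eps n-i|\le3k$. Let a double prime denote a further, independent resampling of all $Y_n$ with $|\eps n-i|\le9k$. The row $\bV_i$ is centered and independent of $(\bV',\bG')$. The pair $(\bV_i,\Delta)$ is independent of $\bG''$. Using \eqref{swap} and omitting terms $O(\kappa^\infty)$, we get
\[
\E[\bV_i\bG F]=-\E[\bV_i\bG'\Delta\bG F]=-\E[\bV_i\bG''\Delta\bG''F]+O_\prec(\kappa^{3/2}\rho_i).
\]
For deterministic $X$ we have $\E[\bV_iX\Delta]=\mathcal C[X]_i$. Condition on $\bG''$, which has the law of $\bG$, and use \eqref{var}. This gives
\[
\E[\bV_i\bG''\Delta\bG''F]=\E\big[\mathcal C[\bG]_i\bG F\big]=\mathcal C[\bM]_i\bM F+O_\prec(\kappa^{1+\nu}\rho_i).
\]
We sum the squared errors over $i$ and use $(\E\mathbf S)\bM+\E[\bV\bG]=1$ to obtain
\[
\big\|(\E\mathbf S-\mathcal C[\bM])\bM-1\big\|\prec\kappa^\nu .
\]
Apply this to $(0,e_\xi)$. The second component is the second relation in \eqref{dy1}. The first component reads
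\[
\overline{(s-\sigma)(\xi^+)}\,\tilde m(\xi)=\kappa\big(e^{\ii y\cdot\xi}+h(\xi)\big)m(\xi)+O_\prec(\kappa^\nu).
\]
Multiplying by $\overline{m(\xi^+)}$ and using \eqref{dy1} gives \eqref{dy2}.
\end{proof}

\subsection{Limits of the moments}\label{limits}

We return to $\Z^d$. By definition, $\sigma(\xi)=\kappa\fint\mathcal K_\eps(\xi,\xi')m(\xi')d\xi'$ with
\[
\mathcal K_\eps(\xi,\xi')=\kappa^{-1}\sum_{j,l,l'}\E[V_{0j}V_{ll'}]\,e^{\ii\xi'\cdot(j-l)+\ii\xi\cdot l'} .
\]
Similarly $h(\xi)=\fint\tilde{\mathcal K}_\eps(\xi,\xi')\tilde m(\xi')d\xi'$, where $\tilde{\mathcal K}_\eps$ has $\bar V_{0j}e^{\ii\kappa q_\eps\cdot j}$ in place of $V_{0j}$. By Lemma \ref{cov}, both kernels converge with all derivatives to the same function $\mathcal K$. Put $v_\xi=\sum_je^{\ii\xi\cdot j}\phi_j^0$. Folding the integral over $\R^d$ onto $K_0$ gives
\[
\mathcal K(\xi,\xi')=\int_{K_0}\E\,|\nabla\bar v_{\xi'}\cdot\Theta\nabla v_\xi|^2dx\ge0 .
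\]
For $\xi\in\Gamma_E$ we have $v_\xi=e^{\ii\xi\cdot x}/\varpi(\xi)$. Indeed, the difference is $\xi$-quasiperiodic, has zero cell averages, and is mapped to a piecewise constant function by $\LL_0-E$. So it vanishes by coercivity on $K_0$. Hence
\begin{equation}\label{shell}
Z(\xi)Z(\xi')\mathcal K(\xi,\xi')=\E\big[(\xi'\cdot\Theta\xi)^2\big]\qquad(\xi,\xi'\in\Gamma_E).
\end{equation}
Define
\[
\sigma_E(\xi)=\fint\frac{\mathcal K(\xi,\xi')}{s_0(\xi',E)-\ii0}\,d\xi',\qquad\omega=\sqrt E,\qquad\lambda=\eta/\omega .
\]
Since $\delta(s_0)=Z\,\delta(\omega_0^2-E)$, relation \eqref{shell} gives
\begin{equation}\label{theta}
Z(\xi)\sigma_E(\xi)=-2\omega\big(\theta(\xi)-\ii\gamma(\xi)\big)\qquad(\xi\in\Gamma_E).
\end{equation}
This defines a real, even and continuous function $\theta$ on $\{0<\omega_0^2<E_0\}$.

\begin{lemma}\label{lim}
{\rm(a)} If $\xi_\eps\to\xi\in\Gamma_E$ and $(\Lambda_\eps(\xi_\eps)-z)/\kappa\to w$, then
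\[
\kappa\,m(\xi_\eps)\to\frac{Z(\xi)}{w+2\omega(\theta(\xi)-\ii\gamma(\xi))}.
\]
{\rm(b)} The functions $\tilde m$ are bounded in $L^1$ and converge weakly, as measures, to $\frac\pi\omega Z\mathfrak g\,\delta(\omega_0^2-E)$. Here $\mathfrak g\in C(\Gamma_E)$ is the unique solution of
\begin{equation}\label{back}
\big(\lambda+2\gamma(\xi)-\ii q\cdot\nabla\omega_0(\xi)\big)\mathfrak g(\xi)=Z(\xi)e^{\ii y\cdot\xi}+\int\Sigma(\xi,d\xi')\,\mathfrak g(\xi').
\end{equation}
\end{lemma}

\begin{proof}
(a) By \eqref{dy1}, $\|m\|_{L^1}\prec1$, so $\|\sigma\|_{C^1}\prec\kappa$. Thus $m\to1/s_0(\cdot,E)$ uniformly away from $\Gamma_E$. Near $\Gamma_E$ we use the coordinates $\varrho$ and $\xi^\circ=\xi/|\xi|$, which converge smoothly as $\eps\to0$. Write $s-\sigma=\varrho-\varsigma(\varrho,\xi^\circ)$, so that $\|\varsigma\|_{C^1}\prec\kappa$.

By \eqref{diss}, $\Im G\ge\kappa\eta_\eps G^*G$. Taking expectations and using Jensen's inequality gives $\Im m\ge\kappa\eta_\eps|m|^2$, that is, $\Im(1/m)\le-\kappa\eta_\eps$. At $\varrho=0$, \eqref{dy1} shows that $1/m=-\varsigma+o(\kappa)$. Hence $\Im\varsigma(0,\xi^\circ)\ge\kappa\eta/2$ for small $\eps$, and consequently $|\varrho|+\kappa\prec|\varrho-\varsigma(0,\xi^\circ)|$. Since $|\varsigma(\varrho,\xi^\circ)-\varsigma(0,\xi^\circ)|\prec\kappa|\varrho|$, we conclude from \eqref{dy1} that
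\[
m=\frac1{\varrho-\varsigma(0,\xi^\circ)}+O_\prec(\kappa^\nu B^2).
\]
The error tends to zero in $L^1$, and $\varsigma(0,\xi^\circ)$ tends to zero within the upper half plane. By the Sokhotski--Plemelj formula, $\fint\varphi_\eps m\to\fint\varphi/(s_0(\cdot,E)-\ii0)$ whenever $\varphi_\eps\to\varphi$ in $C^1$. In particular $M_{00}=\fint m$ is bounded, and $\sigma/\kappa\to\sigma_E$ uniformly. Now (a) follows from \eqref{dy1}, \eqref{factor} and \eqref{theta}. Combining $\sigma=O(\kappa)$ with $|m|\le C\kappa^{-1}$, we also get $|m|\le CB^2$.

(b) The last bound gives $\kappa|m(\xi^+)m(\xi)|\le C\kappa/(\varrho^2+\kappa^2)$. We may therefore apply (a) and dominated convergence in the variables $\xi^\circ$ and $x=(\Lambda_\eps(\xi)-E_\eps)/\kappa$. Passing from $\xi$ to $\xi^+$ shifts $x$ by $x_1+o(1)$, where $x_1=2\omega\,q\cdot\nabla\omega_0$. With $x_2=\omega(\lambda+2\gamma)$ we have
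\[
\int_\R\frac{dx}{(x+x_1+\ii x_2)(x-\ii x_2)}=\frac{2\pi}{2x_2-\ii x_1}.
\]
Consequently, as measures,
\begin{equation}\label{pair}
\kappa\,\overline{m(\xi^+)}\,m(\xi)\rightharpoonup\frac\pi\omega\,\frac{Z^2\,\delta(\omega_0^2-E)}{\lambda+2\gamma-\ii q\cdot\nabla\omega_0}.
\end{equation}
Next, $|\tilde M_{jl}|\le\kappa\,\E\|G\delta_0\|^2\le\eta_\eps^{-1}\Im M_{00}\le C$. By Lemma \ref{cov}, $h$ is therefore bounded in $C^1$, and by \eqref{dy2}, $\tilde m$ is bounded in $L^1$. Along a subsequence, $h\to h_0$ uniformly. By \eqref{dy2} and \eqref{pair}, $\tilde m$ converges along it to the stated measure with
\[
\mathfrak g=\frac{Z\,(e^{\ii y\cdot\xi}+h_0)}{\lambda+2\gamma-\ii q\cdot\nabla\omega_0}.
\]
Passing to the limit in $h=\fint\tilde{\mathcal K}_\eps\tilde m$ and using \eqref{shell} gives $Zh_0=\int\Sigma(\cdot,d\xi')\mathfrak g(\xi')$ on $\Gamma_E$. So $\mathfrak g$ solves \eqref{back}. This equation has exactly one bounded solution, because $\sup_{\Gamma_E}2\gamma/(\lambda+2\gamma)<1$. Hence the whole sequence converges.
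\end{proof}

\subsection{Return to the wave equation}\label{final}

We first define $\Omega$. Let $\omega_*=\frac12\sqrt{E_0}$ and $\mathcal R=\{\omega_*/2<\omega_0\le\omega_*\}$. The sets $\eps\mathcal R$ with small dyadic $\eps$ partition a punctured neighborhood of the origin. We put
\[
\Omega(\eps\xi)=\eps\big(\Lambda_\eps(\xi)^{1/2}+\eps^d\theta(\xi)\big)\qquad(\xi\in\mathcal R),
\]
and $\Omega=\omega_0$ elsewhere. Lemma \ref{poly} gives the expansion of $\Omega$ stated in Theorem \ref{rayleigh}.

The assertions of Theorems \ref{rayleigh} and \ref{rte} are stable under $L^2$-perturbations of $\psi_0$, uniformly in $\eps$. They are also invariant under the dilations $(x,t,\eps)\mapsto(Rx,Rt,R\eps)$, because the jump rates are homogeneous of degree $d+1$. Given any sequence $\eps\to0$, choose $R_\eps\in[1,2)$ such that $R_\eps\eps$ is dyadic, and pass to a subsequence on which $R_\eps$ converges. It thus suffices to consider dyadic $\eps$, provided that in Theorem \ref{rte} we allow $q$ and $y$ to vary along convergent sequences.

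In both proofs we will reduce to the case that $\hat\psi_0$ has compact support in $\{0<\omega_0^2<E_0\}$. We then choose $\chi\in C_c^\infty((0,\sqrt{E_0}))$ with $0\le\chi\le1$ and $\chi=1$ near $\omega_0(\operatorname{supp}\hat\psi_0)$, and define $U\in\ell^2$ by $\hat U=\hat\psi_0/\overline\varpi$ on $[-\pi,\pi]^d$. Then $\chi(\sqrt{\LL_0})P^*U=\psi_0$. By (F1),
\begin{equation}\label{prep}
\E\big\|\chi(\sqrt{\LL_\eps})P^*U-\psi_0\big\|^2\to0 .
\end{equation}
As in \cite{AbH17}, $L^2$-stability lets us replace $\psi_0$ by these well-prepared data, uniformly in time.

\begin{proof}[Proof of Theorem \ref{rayleigh}]
By linearity, density and dyadic dilation, we may assume that $\hat\psi_0$ vanishes outside $\mathcal R$. The operators $\E[P\varphi(\sqrt{\LL_\eps})P^*]$ commute with translations and are positive for $\varphi\ge0$. So their symbols are $\int\varphi\,d\mu^\eps_\xi$, with probability measures $\mu_\xi^\eps$ on $[0,\infty)$ defined for almost every $\xi$. By (F1), $\int\chi\,d\mu^\eps_\xi\to Z(\xi)\chi(\omega_0(\xi))$ in $L^2(d\xi)$. After passing to a subsequence, this holds almost everywhere.

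Fix such a $\xi\in\mathcal R$ with $\hat\psi_0(\xi)\ne0$. For $\Im w>0$ put $\zeta=\Lambda_\eps(\xi)^{1/2}+\kappa w$. We use the identity
\begin{equation}\label{half}
\frac1{x-\zeta}=\frac{2\zeta}{x^2-\zeta^2}+\frac1{x+\zeta}
\end{equation}
together with \eqref{diss} and Lemma \ref{lim}(a) for $z=\zeta^2$. It follows that
\[
\kappa\int\frac{d\mu_\xi^\eps(x)}{x-\zeta}\to\frac{Z(\xi)}{\theta(\xi)-\ii\gamma(\xi)-w}.
\]
The limit is the Stieltjes transform of $Z(\xi)$ times the Cauchy law with center $\theta(\xi)$ and width $\gamma(\xi)$, which is a point mass if $\gamma(\xi)=0$. Hence the images of $\chi\mu_\xi^\eps$ under $x\mapsto(x-\Lambda_\eps(\xi)^{1/2})/\kappa$ converge vaguely to this measure. The total masses converge as well, so the characteristic functions converge locally uniformly:
\[
\sup_{0\le\kappa t\le T}\Big|\int e^{-\ii tx}\chi(x)\,d\mu^\eps_\xi(x)-Z(\xi)\,e^{-\ii t\Omega(\eps\xi)/\eps-\kappa t\gamma(\xi)}\Big|\to0 .
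\]
Let $v(t)$ be the difference inside the norm in \eqref{mean}. Dominated convergence and \eqref{prep} give $\|Pv(t)\|\to0$ uniformly for $\kappa t\le T$.

It remains to remove $P$. The operator $\E e^{-\ii t\sqrt{\LL_\eps}}$ commutes with translations by $\eps\Z^d$, so $\hat v(t)$ vanishes outside $\mathcal R+2\pi\eps^{-1}\Z^d$. By energy conservation, $v(t)$ is bounded in $H^1$. Its part with frequencies outside $\mathcal R$ is therefore $O(\eps)$. On functions with frequencies in $\mathcal R$ the map $P$ is bounded below. Hence $\|v(t)\|\to0$ uniformly.
\end{proof}

\begin{proof}[Proof of Theorem \ref{life}]
For deterministic $v$,
\[
\E\|\psi^\eps-v\|^2=\|\psi_0\|^2-\|\E\psi^\eps\|^2+\|\E\psi^\eps-v\|^2.
\]
So \eqref{mean} implies \eqref{hom}. For fixed $\xi\ne0$ and $t\le\eps^{-d+\delta}$, the phases $t\Omega(\eps\xi)/\eps$ and $t|\mathfrak p(\eps\xi)|^{1/2}/\eps$ differ by $O(\eps^{\delta/2})$. Dominated convergence gives the second claim.

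The infimum in \eqref{fail} is attained at $v=\E u^\eps$. Since $u^\eps=\Re\psi^\eps$, at time $t$ it equals
\[
\tfrac12\big(\|\psi_0\|^2-\|\E\psi^\eps(t)\|^2\big)+\tfrac12\Re\Big(\E\int\psi^\eps(t)^2-\int(\E\psi^\eps(t))^2\Big).
\]
As $\LL_\eps$ is real and symmetric, $\int\psi^\eps(t)^2=\int\psi_0\,\psi^\eps(2t)$. The multipliers in \eqref{mean} are even and form a semigroup. Hence the second bracket tends to zero, and the first gives \eqref{fail}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rte}]
We may assume that $\|\psi_0\|=1$ and $\hat\psi_0\in C_c^\infty(\R^d\setminus\{0\})$. After a dyadic dilation, $\hat\psi_0$ is supported in $\{|\xi|\le H\}$, where $H>0$ is as small as we like. This amounts to refining the mesh. Then $\|\nabla\psi^\eps(t)\|\le CH$ for all $t$. At the price of errors $O(H)+o(1)$ that are uniform in $\tau$, we may therefore take $y\in\Z^d$ fixed and replace $J^\eps$ by
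\[
J_P^\eps(\tau)=\E\big\langle AP\psi^\eps(\tau/\kappa),P\psi^\eps(\tau/\kappa)\big\rangle .
\]
We use the data \eqref{prep}. Let $\lambda>0$, $\zeta=\omega+\ii\kappa\lambda/2$ and $R_\omega=(\sqrt{\LL_\eps}-\zeta)^{-1}\chi(\sqrt{\LL_\eps})$. Plancherel's theorem in time gives
\[
\int_0^\infty e^{-\lambda\tau}J_P^\eps(\tau)\,d\tau=\frac\kappa{2\pi}\int_\R\E\big\langle APR_\omega P^*U,PR_\omega P^*U\big\rangle\,d\omega+o(1),
\]
and $\kappa\int\|R_\omega P^*U\|^2d\omega\le C$. By \eqref{half} and the smoothness of $\chi$,
\[
\big\|R_\omega-2\zeta\chi(\omega)(\LL_\eps-\zeta^2)^{-1}\big\|\le\frac C{1+|\omega|}.
\]
By the Cauchy--Schwarz inequality and \eqref{diss}, the Laplace transform therefore equals
\[
\frac1{2\pi}\int4\omega^2\chi(\omega)^2\fint\tilde m(\xi)\,\hat U(\xi)\,\overline{\hat U(\xi^+)}\,d\xi\,d\omega+o(1),
\]
where $\tilde m$ is taken at $z=\zeta^2$. Lemma \ref{lim}(b) gives the limit of the inner integral for each $\omega$. The lemma applies along any convergent sequence of $\omega\in\operatorname{supp}\chi$, so the inner integral is also uniformly bounded. Since $Z|\hat U|^2=|\hat\psi_0|^2$ and $\int_0^\infty2\omega\,\delta(\omega_0^2-\omega^2)d\omega=1$, we obtain
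\[
\int_0^\infty e^{-\lambda\tau}J_P^\eps(\tau)\,d\tau\to\int\mathfrak g(\xi)\,|\hat\psi_0(\xi)|^2\frac{d\xi}{(2\pi)^d}.
\]
Conditioning on the first jump shows that the solution of \eqref{back} is
\[
\mathfrak g(\xi)=\int_0^\infty e^{-\lambda\tau}\,\E\big[e^{\ii q\cdot x_\tau+\ii y\cdot\xi_\tau}Z(\xi_\tau)\,\big|\,\xi_0=\xi\big]d\tau .
\]
The functions $J_P^\eps$ are uniformly bounded, and the exponentials span a dense subspace of $L^1(0,\infty)$. Thus $J_P^\eps$ converges weak-$\ast$ to $\int e^{\ii q\cdot x+\ii y\cdot\xi}Z(\xi)\,d\mathcal W_\tau$. On the support of $\mathcal W_\tau$ we have $Z=1+O(H^2)$. So every weak-$\ast$ limit of $J^\eps$ is within $O(H)$ of the asserted one in $L^\infty$. Since $H$ is arbitrary, the proof is complete.
\end{proof}

\section{A model problem}\label{model}

We finish by verifying that the time scale in Theorem \ref{life} is attained by the standard two-phase medium, for every contrast and every volume fraction.

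\begin{proposition}[Random checkerboard]
Let $a=Y_nI$ on $n+[0,1)^d$, where $Y_n\in\{\alpha,\beta\}$, $\alpha<\beta$, and both values have positive probability. Then $\gamma(\xi)\ge c|\xi|^{d+1}$ with $c>0$.
\end{proposition}

\begin{proof}
By continuity and homogeneity it suffices to show that $\xi\cdot\Theta\xi$ is not almost surely zero for $\xi\ne0$. Let $a^+$ and $a^-$ be the media in which $Y_0$ is set to $\beta$ and to $\alpha$. Their laws are absolutely continuous with respect to that of $a$, so the corresponding fields $e^\pm=\Psi^\pm\xi$ are defined almost surely. Let $\nabla v\in L^2(\R^d)$ solve
\[
-\nabla\cdot(a^-\nabla v)=(\beta-\alpha)\nabla\cdot(1_{K_0}e^+).
\]
Then $e^+-e^--\nabla v$ is the gradient of an $a^-$-harmonic function on $\R^d$. By the sublinearity of correctors \cite{JKO94} and Poincar\'e's inequality for $v$, its root mean square oscillation on $B_R$ is $o(R)$. Caccioppoli's inequality and (F2) show that it is constant. Testing the equation for $v$ with $v$ now gives
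\[
X:=(\beta-\alpha)\int_{K_0}e^+\cdot e^-=(\beta-\alpha)\int_{K_0}|e^+|^2+\int_{\R^d}a^-\nabla v\cdot\nabla v\ge0 .
\]
If $X=0$, then both $e^+$ and $e^-$ vanish on $K_0$. This cannot hold almost surely, because $\E\int_{K_0}\Psi\xi=\xi$. Therefore $\E[\xi\cdot\Theta\xi\,|\,Y_0=\beta]=\mathbb P(Y_0=\alpha)\,\E X>0$.
\end{proof}

\end{document}
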